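\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem{questionintro}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ohat}{\widehat{\OO}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
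\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Noether--Lefschetz special points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a smooth projective family over a number field, the points of bounded height and arbitrary degree whose fiber acquires an extra algebraic cycle are not Zariski dense. It follows that abelian varieties over $\Qbar$ of fixed dimension and bounded Faltings height have finitely many endomorphism rings, that finitely many of them have complex multiplication, and that finitely many lie in each isogeny class. The last statement is a conjecture of Mocz, which Kisin and Mocz proved under the Mumford--Tate conjecture. The proof uses the Hodge--Tate filtration at a single prime.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K\subset\Qbar\subset\C$ be a number field, $S\subset\PP^N_K$ a smooth geometrically connected quasiprojective variety, and $\varphi:X\to S$ a smooth projective morphism. Call $x\in S(\Qbar)$ \emph{Noether--Lefschetz special}, or simply \emph{special}, if the class of some algebraic cycle on $X_x$ fails to remain a Hodge class under parallel transport along some path in $S(\C)$. For example, every point where the Picard rank jumps is special. The special points lie on countably many proper subvarieties, and they are often Zariski dense. Writing $h$ for the absolute logarithmic Weil height on $\PP^N(\Qbar)$, we study the following question.

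\begin{questionintro}\label{question}
Can a set of special points of bounded height be Zariski dense in $S$?
\end{questionintro}

The degrees of the points are not bounded, so Northcott's theorem does not apply. Question~\ref{question} contains two known problems about the stable Faltings height $h_F$ of abelian varieties of fixed dimension over $\Qbar$. The first is to show that only finitely many CM abelian varieties have bounded height. Mocz~\cite{Mocz} proved this assuming the Colmez and Artin conjectures. The second is Mocz's conjecture that an isogeny class contains only finitely many abelian varieties of bounded height. For non-CM elliptic curves this follows from Szpiro and Ullmo~\cite{SU}, and Kisin and Mocz~\cite{KM} proved it assuming the Mumford--Tate conjecture. Our main result answers Question~\ref{question} for every family.

\begin{theoremintro}\label{thm:main}
For every real number $B$, the special points $x\in S(\Qbar)$ with $h(x)\le B$ are not Zariski dense in $S$.
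\end{theoremintro}

For instance, among the surfaces of degree $d\ge4$ in $\PP^3$ whose equation has height at most $B$, all those outside a proper Zariski closed set have Picard rank one. In any family, the fibers of bounded height have finitely many N\'eron--Severi lattices, see Corollary~\ref{cor:NS}. For abelian varieties, we obtain both statements above unconditionally.

\begin{theoremintro}\label{thm:abelian}
Fix $g$ and $B$, and let $\mathcal{B}$ be the set of isomorphism classes of abelian varieties $A$ over $\Qbar$ of dimension $g$ with $h_F(A)\le B$.
\begin{enumerate}
\item The rings $\End(A)$ for $A\in\mathcal{B}$ fall into finitely many isomorphism classes.
\item Only finitely many $A\in\mathcal{B}$ have complex multiplication.
\item Each isogeny class over $\Qbar$ meets $\mathcal{B}$ in a finite set.
\end{enumerate}
\end{theoremintro}

Andr\'e~\cite{Andre}, using Hilbert irreducibility in the manner of Serre and Terasoma, proved that some closed fiber has the generic Picard rank. Maulik and Poonen~\cite{MP} showed that, in families with good reduction, the locus where the rank jumps is $p$-adically nowhere dense. Cadoret and Tamagawa~\cite{CT} obtained finiteness for points of bounded degree on a curve, and Baldi, Binyamini, and Urbanik~\cite{BBU} recently proved that Hodge generic algebraic points are dense. As for bounded height, Habegger~\cite{Habegger} treated curves in a product of two modular curves, and the case of roots of unity can be deduced from the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier~\cite{DZ}. Masser and W\"ustholz~\cite{MW} bound the discriminant of $\End(A)$ in terms of the height and the degree of a field of definition. Theorem~\ref{thm:abelian}(1) shows that the degree is not needed.

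The proof rests on the fact that an algebraic class lies in a particular step of the Hodge--Tate filtration. On the covers of $S$ that trivialize cohomology modulo powers of $p$, this confines all Galois conjugates of a suitable lift of a special point to a small $p$-adic region. We alter a metric on that region and apply Zhang's inequality, following the variational method of Szpiro, Ullmo, and Zhang~\cite{SUZ}. The use of Hodge--Tate theory and purity to control heights goes back to Faltings~\cite{Faltings}, and $p$-adic Hodge theory is also central to \cite{Mocz,KM}. In Section~\ref{sec:local} we carry out the argument for local systems. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:geometric} and Theorem~\ref{thm:abelian} in Section~\ref{sec:finite}.

Our proof is not effective. It also leaves open the analogue of Theorem~\ref{thm:main} for Hodge classes that are not known to be algebraic.

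\section{Prerequisites}\label{sec:prereq}

Fix a prime $p$. For a place $w\mid p$ of $K$, normalize the absolute value on $K_w$ by $|p|=1/p$ and put $c_w=[K_w:\Q_p]/[K:\Q]$. For a $K$-scheme $Y$ of finite type, $Y_w^\an$ is the Berkovich space of $Y\otimes_K K_w$. All affinoids are strictly affinoid.

Let $Y$ be an integral normal projective $K$-scheme of dimension $n$, and let $\Lbar$ be an ample line bundle with a semipositive adelic metric. Write $h_{\Lbar}$ for the associated absolute height on $Y(\Qbar)$, and set
\[
h_{\Lbar}(Y)=\frac{\Lbar^{\,n+1}}{(n+1)[K:\Q]\deg_L Y}.
\]
For $\OO(1)$ on $\PP^n$ with the \emph{standard metric} $\|s\|=|s|/\max_i|x_i|$ at every place, the height of points is $h$ and the height of $\PP^n$ is $0$. By the projection formula, every finite cover of $\PP^n$ has height $0$ for the pulled back metric.

\begin{theorem}[Zhang {\cite[Theorem 1.10]{Zhang}}]\label{thm:zhang}
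If $\Sigma\subset Y(\Qbar)$ has Zariski dense image in $Y$, then $\sup_{y\in\Sigma}h_{\Lbar}(y)\ge h_{\Lbar}(Y)$.
\end{theorem}

When $Y$ is not geometrically connected, one applies Zhang's theorem over the field of constants of $Y$.

Let $\Lbar(u)$ be obtained from $\Lbar$ by multiplying the metric at $w$ by $e^{-u}$, where $u$ is a continuous function on $Y_w^\an$. Then $h_{\Lbar(u)}(y)-h_{\Lbar}(y)$ is $c_w$ times the average of $u$ over the $K$-conjugates of $y$. If both metrics at $w$ are semipositive model metrics, then by \cite{CL},
\begin{equation}\label{eq:change}
h_{\Lbar(u)}(Y)=h_{\Lbar}(Y)+\frac{c_w}{n+1}\sum_{i=0}^{n}\int u\,d\nu_i,
\qquad
\nu_i=\frac{c_1(\Lbar(u))_w^{\,i}\,c_1(\Lbar)_w^{\,n-i}}{\deg_LY},
\end{equation}
and each $\nu_i$ is a probability measure on $Y_w^\an$.

Gubler and Martin~\cite[\S\S2--3]{GM} prove that, on a proper scheme, piecewise linear metrics are model metrics, and that their semipositivity is local on the Berkovich space. Applied to local pullbacks of the standard metric, this gives the following criterion.

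\begin{lemma}\label{lem:GM}
Suppose that each point of $Y_w^\an$ has an affinoid neighborhood on which a given metric on $L$ has the form $\|s\|=|s|/\max_i|s_i|$, for finitely many analytic sections $s_i$ without common zero. Then it is a semipositive model metric.
\end{lemma}

By a \emph{local system} we mean the $\Q_p$-sheaf attached to a lisse \'etale $\Z_p$-sheaf. A local system on $S$ is \emph{de Rham} if its stalks at closed points are de Rham at all places above $p$. This property passes to subquotients. Let $\Ohat$ be the completed structure sheaf on the pro-\'etale site of $S_w^\an$. We need the following results of Scholze and of Liu and Zhu.

\begin{theorem}\label{thm:padic}
Let $\V$ be a de Rham local system on $S$, and let $w\mid p$.
\begin{enumerate}
\item There is a vector bundle $D_w(\V)$ on $S_w^\an$, functorial in $\V$, with an integrable connection and a decreasing filtration $\Fil^\bullet$ by subbundles. Its fiber at a classical point $x$ is the filtered space $D_{\dR}(\V_x)$. In particular, $D_w$ and $\gr^iD_w$ are exact functors.
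\item The sheaf $\V\otimes\Ohat$ has a functorial increasing filtration $\Fil_\bullet$, the Hodge--Tate filtration, with functorial isomorphisms
\[
\Fil_i/\Fil_{i-1}\cong\gr^iD_w(\V)\otimes\Ohat(-i).
\]
\item The local system $R^{2c}\varphi_*\Q_p(c)$ is de Rham. Its $D_w$ is the analytification of $H^{2c}_{\dR}(X/S)$ with the Gauss--Manin connection, and $\Fil^0$ is the step $F^c$ of the Hodge filtration. At classical points, this identification matches \'etale and de Rham cycle classes up to a nonzero scalar.
\end{enumerate}
\end{theorem}

For (1), see \cite[Theorem 3.9]{LZ}. For (2), see \cite[Proposition 7.9]{Scholze} and \cite[\S2.2]{CS}. For (3), see \cite[Theorem 8.8]{Scholze}, and see \cite[\S3]{BS} for the compatibility with base change and cycle classes.

The \emph{Hodge degrees} of $\V$ at $w$ are the integers $i$ with $\gr^iD_w(\V)\ne0$, counted with multiplicity the rank. Thus $\Q_p(-1)$ has Hodge degree $1$. For $x\in S(\Qbar)$, a \emph{Tate vector} in $\V_x$ is a vector fixed by an open subgroup of $\Gal(\Qbar/K(x))$. An open subgroup of a local Galois group has no nonzero invariants in $\C_p(-i)$ for $i\neq0$, by Tate~\cite{Tate}. Hence Theorem~\ref{thm:padic}(2) shows that
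\begin{equation}\label{eq:tate}
\text{every Tate vector lies in $\Fil_0$, for every $K$-embedding $\Qbar\to\overline{K}_w$.}
\end{equation}

\section{Local System Case}\label{sec:local}

In this section we prove the following statement.

\begin{theorem}\label{thm:local}
Let $n=\dim S\ge1$ and let $\V$ be a de Rham local system on $S$. Assume that every nonzero sub-local system of $\V$ has a positive Hodge degree at some place of $K$ above $p$. Then, for every $B$, the set of $x\in S(\Qbar)$ such that $h(x)\le B$ and $\V_x$ contains a nonzero Tate vector is not Zariski dense.
\end{theorem}

\begin{remark}
The sign in the hypothesis matters. The Kummer extension of $\Q_p$ by $\Q_p(1)$ on $\mathbb{G}_m$ has a nonzero Tate vector at every root of unity, and its Hodge degrees are $-1$ and $0$.
\end{remark}

The proof requires approximating functions at infinite level. Let $U$ be a smooth affinoid over $K_w$ and $\widetilde U=\varprojlim U_j$ a tower of finite \'etale covers of $U$. Write $|\widetilde U|$ for the inverse limit of the Berkovich spaces of the $U_j$. It is compact and Hausdorff.

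\begin{lemma}\label{lem:approx}
Let $F\in\Ohat(\widetilde U)$. Then $|F|$ is continuous on $|\widetilde U|$. For every $y\in|\widetilde U|$ and $\varepsilon>0$, there are an index $j$, an affinoid neighborhood $\Omega$ of the image of $y$ in $U_j$, and $F'\in\OO(\Omega)$ such that $|F-F'|<\varepsilon$ at all points above $\Omega$.
\end{lemma}

\begin{proof}
Cover $\widetilde U$ by finitely many affinoid perfectoid objects, see \cite[\S4]{Scholze}. The disjoint union of their Berkovich spectra is compact and maps continuously onto $|\widetilde U|$, so this map is a quotient map. The pullback of $|F|$ is continuous, hence so is $|F|$.

Let $y_j\in U_j$ be the image of $y$, let $\mathcal H$ be the union of the completed residue fields $\mathcal H(y_j)$, and let $C$ be a completed algebraic closure of $\mathcal H$. The value $F(y)\in C$ is fixed by all continuous automorphisms of $C$ over $\mathcal H$. By the Ax--Sen--Tate theorem~\cite{Ax}, it lies in the closure of $\mathcal H$. The local ring at $y_j$ has dense image in $\mathcal H(y_j)$. Thus there is an analytic function $F'$ on an affinoid neighborhood of some $y_j$ with $|F-F'|(y)<\varepsilon$. By the first assertion applied to $F-F'$, this inequality holds on a neighborhood of $y$. After increasing $j$, that neighborhood contains the preimage of an affinoid neighborhood of $y_j$.
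\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that the set in question is Zariski dense.

\smallskip
\emph{Step 1: a tower of covers.}
Choose a finite linear projection $\pi$ from the closure of $S$ in $\PP^N$ onto $\PP^n$. Shrinking $S$ changes neither the sub-local systems of $\V$ nor their Hodge degrees. We may therefore assume that $\pi:S\to\{Q\ne0\}$ is finite \'etale, for a form $Q$ over $K$ of degree $d\ge1$. There is a constant $B'$ such that $h(x)\le B$ implies $h(\pi(x))\le B'$.

Let $\Lambda$ be a monodromy-stable lattice in a stalk of $\V$. Let $G$ be the image of the arithmetic fundamental group of $S$ in $\GL(\Lambda)\times\Z_p^\times$, where the second component is the cyclotomic character. Let $\widetilde S=\varprojlim S_j$ be the corresponding $G$-cover, with each $S_j\to S$ connected, finite, and Galois. On $\widetilde S$, the sheaf $\Z_p(1)$ is trivialized and $\V$ is identified with $\Lambda\otimes\Q_p$. Let $Y_j$ be the normalization of $\PP^n$ in the function field of $S_j$. Let $\Lbar$ be the pullback to $Y_j$ of $\OO(d)$ with its standard metric.

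Call $v\in\Lambda$ a Tate vector at $y\in\widetilde S(\Qbar)$ if it corresponds to a Tate vector in $\V_x$, where $x$ is the image of $y$. For $v\in\Lambda\smallsetminus p\Lambda$ and $m\ge1$, let $\Sigma(v,m)$ be the set of $y\in\widetilde S(\Qbar)$ with $h(x)\le B$ at which some Tate vector is congruent to $v$ modulo $p^m\Lambda$. For each $m$ there are finitely many such sets, so one of them has Zariski dense image in $S$. Since $\Lambda\smallsetminus p\Lambda$ is compact, we can fix a single $v$ such that
\begin{equation}\label{eq:dense}
\Sigma(v,m)\text{ has Zariski dense image in $S$ for every $m$.}
\end{equation}
The span of $Gv$ defines a nonzero sub-local system $\W\subset\V$. Fix a place $w\mid p$ at which $\W$ has a positive Hodge degree. Scale $Q$ so that its Gauss norm at $w$ is $1$. Then $\|Q\|\le1$ on $(\PP^n)^\an_w$, with equality at the Gauss point $\xi$.

\smallskip
\emph{Step 2: equations for the Hodge--Tate condition.}
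Let $T=\varprojlim (Y_j)_w^\an$, a compact space with an action of $G$. At a point $y\in T$ above $S_w^\an$, the Hodge--Tate filtration gives a subspace $\Fil_0(y)$ of the extension of $\Lambda$ to the completed residue field of $y$. These subspaces are $G$-equivariant.

For an integer $M\ge1$, let $U\subset S_w^\an$ be the affinoid on which $\|Q\|\ge p^{-M-1}$, and let $\widetilde U$ be its preimage in the tower. Let $r$ be the rank of $\Fil_0$. By Theorem~\ref{thm:padic}(2), $\det\Fil_0$ is a Tate twist of $\mathcal N\otimes\Ohat$ for a line bundle $\mathcal N$ on $S_w^\an$. On $U$, the bundle $\mathcal N$ is generated by finitely many sections. They give elements
\[
\omega_1,\dots,\omega_s\in\textstyle\bigwedge^r\Lambda\otimes\Ohat(\widetilde U)
\]
that span $\det\Fil_0(y)$ at every $y\in|\widetilde U|$. For $\lambda\in\Lambda$, let $F(\lambda)$ be the tuple of all coordinates of $\lambda\wedge\omega_1,\dots,\lambda\wedge\omega_s$, and let $|F(\lambda)|$ be the maximum of their absolute values. The map $F$ is $\Z_p$-linear, and
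\begin{equation}\label{eq:F}
F(\lambda)(y)=0\quad\Longleftrightarrow\quad\lambda\in\Fil_0(y).
\end{equation}
After multiplying the $\omega_i$ by a power of $p$, we have $|F(\lambda)|\le1$ on $|\widetilde U|$ for all $\lambda\in\Lambda$.

\smallskip
\emph{Step 3: the fiber over the Gauss point.}
The probability measures $c_1(\Lbar)_w^n/\deg_LY_j$ are $G$-invariant, compatible under pushforward, and supported above $\xi$. They define a $G$-invariant probability measure $\mu$ on the compact fiber $T_\xi\subset|\widetilde U|$. Set
\[
E=\{y\in T_\xi: v\notin\Fil_0(y)\},\qquad \delta=\mu(E).
\]
Neither $E$ nor $\delta$ depends on $M$. The set $E$ is open in $T_\xi$ by \eqref{eq:F} and Lemma~\ref{lem:approx}.

We claim that $E$ meets every $G$-orbit in $T_\xi$. Otherwise $Gv\subset\Fil_0(y)$ for some $y$, so the fiber of $\W\otimes\Ohat$ at $y$ lies in $\Fil_0(y)$. But for some $i>0$, the bundle $\gr^iD_w(\W)$ is a nonzero subbundle of $\gr^iD_w(\V)$. By Theorem~\ref{thm:padic}(2), the fiber of $\W\otimes\Ohat$ then contains a vector outside $\Fil_{i-1}(y)$, a contradiction. Thus finitely many translates of $E$ cover $T_\xi$, and $\delta>0$.

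\smallskip
\emph{Step 4: a new metric.}
For an integer $a\ge1$, put $m=aM$ and $\kappa=m\log p$. Define $u:T\to[-\kappa,0]$ by
\[
u=\log\max\bigl(|F(v)|\,\|Q\|^a,\ p^{-m}\bigr)\ \text{ on }|\widetilde U|,
\qquad u=-\kappa\ \text{ elsewhere}.
\]
We claim that $u$ descends to $(Y_j)_w^\an$ for some $j$, and that $\Lbar^{\otimes a}(u)$ has a semipositive model metric at $w$.

On the open set $\|Q\|<p^{-M}$ we have $u=-\kappa$. There the new metric has the form in Lemma~\ref{lem:GM}, with the sections $p^mx_l^{da}$ for $0\le l\le n$.

Every other point of $T$ lies in the open set $\|Q\|>p^{-M-1}$, which is contained in $|\widetilde U|$. Near such a point, Lemma~\ref{lem:approx} gives analytic functions $F_i'$ at a finite level that differ from the entries of $F(v)$ by less than $p^{-m}$. Since $\|Q\|\le1$, replacing the entries by the $F_i'$ does not change $u$. There the new metric is
\[
\|s\|\,e^{-u}=\frac{|s|}{\max_{i,l}\bigl(|F_i'Q^a|,\ |p^mx_l^{da}|\bigr)}.
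\]
Finitely many of these neighborhoods cover $T$, and they all come from one level $j$. Hence $u$ descends to that level, and Lemma~\ref{lem:GM} proves the claim.

\smallskip
\emph{Step 5: comparison of heights.}
Let $y\in\Sigma(v,m)$, and let $\lambda\equiv v\pmod{p^m\Lambda}$ be a Tate vector at $y$. Each $K$-embedding $\Qbar\to\overline K_w$ gives a point $y'\in T$. If $y'\in|\widetilde U|$, then $F(\lambda)(y')=0$ by \eqref{eq:tate} and \eqref{eq:F}. In that case
\[
|F(v)|(y')=|F(v-\lambda)|(y')\le p^{-m},
\]
so $u(y')=-\kappa$. If $y'\notin|\widetilde U|$, then $u(y')=-\kappa$ by definition. Thus $u=-\kappa$ at every $K$-conjugate of the image $y_j\in Y_j(\Qbar)$, and
\[
h_{\Lbar^{\otimes a}(u)}(y_j)\le adB'-c_w\kappa.
\]
These points are Zariski dense in $Y_j$, by \eqref{eq:dense} and because $S_j$ is irreducible and finite over $S$.

On the other hand, $h_{\Lbar^{\otimes a}}(Y_j)=0$. In \eqref{eq:change}, the measure $\nu_0$ is the image of $\mu$, and each of the other $n$ integrals is at least $-\kappa$. Hence
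\[
h_{\Lbar^{\otimes a}(u)}(Y_j)\ge\frac{c_w}{n+1}\Bigl(\int u\,d\mu-n\kappa\Bigr).
\]
Theorem~\ref{thm:zhang} now gives $adB'\ge\frac{c_w}{n+1}\int(u+\kappa)\,d\mu$, that is,
\[
dB'\ \ge\ \frac{c_wM\log p}{n+1}\int\Bigl(1+\frac{u}{\kappa}\Bigr)d\mu .
\]
Keep $M$ fixed and let $a\to\infty$. The tuple $F(v)$ does not depend on $a$, and $\|Q\|=1$ on $T_\xi$. So the integrand, which takes values in $[0,1]$, converges pointwise on $T_\xi$ to the indicator function of $E$. By dominated convergence,
\[
dB'\ \ge\ \frac{c_w\,\delta\log p}{n+1}\,M.
\]
Since $\delta>0$ and $M$ is arbitrary, this is a contradiction.
\end{proof}

\section{Geometric Case}\label{sec:geometric}

Fix $c$ and let $\HH=R^{2c}\varphi_*\Q_p(c)$. Let $\HH_0\subset\HH$ be the sum of all sub-local systems that have no positive Hodge degree at any place above $p$. Since $\gr^iD_w$ is exact, this property is preserved by sums and extensions. Hence $\HH_0$ has no positive Hodge degree, and $\HH/\HH_0$ satisfies the hypothesis of Theorem~\ref{thm:local}. It remains to show that the classes responsible for special points survive in this quotient.

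\begin{lemma}\label{lem:purity}
All Hodge degrees of $\HH_0$, at all places above $p$, are zero.
\end{lemma}

\begin{proof}
Choose $x\in S(\Qbar)$, and let $\rho$ be the representation of $\Gal(\Qbar/\Q)$ induced from the representation $\HH_{0,x}$ of $\Gal(\Qbar/K(x))$. It is de Rham at $p$. Its Hodge degrees are those of $\HH_0$ at the places above $p$, each occurring with positive multiplicity. By class field theory, the Hodge--Tate character $\det\rho$ is a finite order character times $\Q_p(-t)$, where $t$ is the sum of the Hodge degrees of $\rho$. By Deligne~\cite{Deligne}, the Frobenius eigenvalues of $\rho$ at almost all primes are algebraic numbers of complex absolute value $1$. Thus $t=0$. As no Hodge degree is positive, all are zero.
\end{proof}

\begin{proposition}\label{prop:survive}
Let $x\in S(\Qbar)$ and let $z$ be an algebraic cycle of codimension $c$ on $X_x$. If the \'etale class of $z$ lies in $\HH_{0,x}$, then the Betti class of $z$ remains a Hodge class along every path in $S(\C)$.
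\end{proposition}

\begin{proof}
Let $K'\supset K$ be a number field over which $x$ and $z$ are defined. Over the completed local ring of $S_{K'}$ at $x$, there is a unique horizontal section $\sigma$ of $H^{2c}_{\dR}(X/S)$ with value $\cl_{\dR}(z)$ at $x$.

Choose a place of $K'$ above a place $w\mid p$ of $K$, and extend scalars to the completion. By Theorem~\ref{thm:padic}, $D_w(\HH_0)$ is a subbundle of $H^{2c}_{\dR}(X/S)^\an$ that is stable under the connection, and its fiber at $x$ contains $\cl_{\dR}(z)$. Hence $\sigma$ is a formal section of $D_w(\HH_0)$. By Lemma~\ref{lem:purity},
\[
D_w(\HH_0)=\Fil^0D_w(\HH_0)\subset F^c.
\]
So the image of $\sigma$ in $H^{2c}_{\dR}(X/S)/F^c$ vanishes after this extension of scalars, and therefore vanishes over $K'$.

Over $\C$, the section $\sigma$ is, up to a constant factor, the Taylor series of the flat continuation of the Betti class of $z$. This continuation thus lies in $F^c$ near $x$. By analytic continuation, it lies in $F^c$ on the whole universal cover of $S(\C)$. A rational class in $F^cH^{2c}$ is a Hodge class.
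\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\dim S=0$, there are no special points. Otherwise, let $x$ be special because of a cycle of codimension $c$. The \'etale class of this cycle is a Tate vector, and its image in $(\HH/\HH_0)_x$ is nonzero by Proposition~\ref{prop:survive}. By Theorem~\ref{thm:local}, the points of this kind with $h(x)\le B$ are not Zariski dense. Only finitely many values of $c$ occur, so the theorem follows.
\end{proof}

\section{Finiteness}\label{sec:finite}

We now apply Theorem~\ref{thm:main} to subvarieties of the base. Note that whether a point is special depends on the subvariety to which the family is restricted.

\begin{proposition}\label{prop:strata}
Let $X\to S$ be a smooth projective family over any quasiprojective variety $S\subset\PP^N_{\Qbar}$, and fix $B$. Then $S$ is a finite union of smooth irreducible locally closed subvarieties $S_i$ such that no point of $S_i(\Qbar)$ of height at most $B$ is special for $X|_{S_i}\to S_i$.
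\end{proposition}

\begin{proof}
The smooth locus of each irreducible component of $S$, together with the family over it, is defined over a number field. By Theorem~\ref{thm:main}, it has a dense open subset containing no special point of height at most $B$. The complement of these subsets has smaller dimension, and we conclude by induction.
\end{proof}

\begin{corollary}\label{cor:NS}
The groups $\NS(X_x)$ with $h(x)\le B$, equipped with their top intersection forms, fall into finitely many isomorphism classes.
\end{corollary}

\begin{proof}
Let $x,x'\in S_i(\Qbar)$ have height at most $B$. Neither is special on $S_i$. By the Lefschetz theorem on $(1,1)$-classes, parallel transport along a path in $S_i(\C)$ maps $\NS(X_x)$ into $\NS(X_{x'})$, and transport along the reverse path gives the inverse. Parallel transport preserves cup products.
\end{proof}

We finish with the application to abelian varieties.

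\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
First consider only those $A\in\mathcal B$ that admit a principal polarization. Let $\mathcal A\to S$ be the universal principally polarized abelian variety of dimension $g$ with level $3$ structure. Embed $S$ in projective space by modular forms of a suitable weight $k$. Faltings' comparison of heights \cite[\S3]{Faltings}, \cite[\S V.4]{FC} states that
\[
|h(x)-k\,h_F(\mathcal A_x)|=O\bigl(\log(2+h(x))\bigr)\qquad\text{on }S(\Qbar).
\]
Hence the abelian varieties under consideration are fibers over points of bounded Weil height.

Fix an abelian variety $A_0$ over $\Qbar$, and apply Proposition~\ref{prop:strata}, with this bound, to the family $\mathcal A\times_S\mathcal A\times A_0$. Using the polarization, a homomorphism from $\mathcal A_x$ to itself or to $A_0$ is the same as an integral Hodge class in the corresponding K\"unneth component $H^1\otimes H^1$. Such a class is a divisor class. So if $x\in S_i(\Qbar)$ satisfies the height bound, then all these homomorphisms remain morphisms of Hodge structures along every path in $S_i(\C)$.

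Parallel transport therefore identifies the endomorphism rings at any two such points of $S_i$, which gives (1). If $\mathcal A_x$ has complex multiplication, or is isogenous to $A_0$, then the same holds for every fiber over $S_i(\C)$. Only countably many points of $S(\C)$ have either property, so $S_i$ is then a point. This gives (2) and (3).

For arbitrary $A\in\mathcal B$, the abelian variety $Z(A)=(A\times A^\vee)^4$ admits a principal polarization by Zarhin's trick. It has dimension $8g$ and height $8h_F(A)$. By the case just treated, the rings $R=\End(Z(A))$ fall into finitely many isomorphism classes. For some idempotent $e\in R$ we have $\End(A)\cong eRe\cong\End_R(eR)$. Each $R$ is an order in a semisimple $\Q$-algebra, so it has finitely many isomorphism classes of right ideals by the Jordan--Zassenhaus theorem. This proves (1).

If $A$ has complex multiplication, then so does $Z(A)$. If $A$ is isogenous to a fixed $A_1$, then $Z(A)$ is isogenous to $A_1^8$. In either case, there are finitely many possibilities for $Z(A)$. An abelian variety has finitely many direct factors up to isomorphism \cite[Theorem 18.7]{Milne}, which proves (2) and (3).
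\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem{Ax} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970).

\bibitem{BBU} G.~Baldi, G.~Binyamini, and D.~Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem{BS} L.~A. Betts and J.~Stix, \emph{Galois sections and $p$-adic period mappings}, Ann. of Math. \textbf{201} (2025).

\bibitem{CT} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem{CL} A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. \textbf{595} (2006).

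\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974).

\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007).

\bibitem{Faltings} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{GM} W.~Gubler and F.~Martin, \emph{On Zhang's semipositive metrics}, Doc. Math. \textbf{24} (2019).

\bibitem{Habegger} P.~Habegger, \emph{Weakly bounded height on modular curves}, Acta Math. Vietnam. \textbf{35} (2010).

\bibitem{KM} M.~Kisin and L.~Mocz, \emph{Heights in the isogeny class of an abelian variety}, preprint.

\bibitem{LZ} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

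\bibitem{MW} D.~Masser and G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994).

\bibitem{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012).

\bibitem{Milne} J.~S. Milne, \emph{Abelian varieties}, in Arithmetic geometry (G.~Cornell and J.~Silverman, eds.), Springer, 1986.

\bibitem{Mocz} L.~Mocz, \emph{A new Northcott property for Faltings height}, preprint, 2017.

\bibitem{Scholze} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, \textbf{4} (2016).

\bibitem{SU} L.~Szpiro and E.~Ullmo, \emph{Variation de la hauteur de Faltings dans une classe de $\Qbar$-isog\'enie de courbe elliptique}, Duke Math. J. \textbf{97} (1999).

\bibitem{SUZ} L.~Szpiro, E.~Ullmo, and S.~Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. \textbf{127} (1997).

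\bibitem{Tate} J.~Tate, \emph{$p$-divisible groups}, in Proceedings of a conference on local fields, Springer, 1967.

\bibitem{Zhang} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995).

\end{thebibliography}

\end{document}
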